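\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sP}{\mathsf{P}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Fractal restrictions of arithmetic eigenfunctions]{Fractal restrictions of arithmetic eigenfunctions across the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

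\begin{document}

\begin{abstract}
Let $\psi$ be a Hecke--Maass form on a compact arithmetic hyperbolic surface, and let $\mu$ be a Borel measure of dimension $\alpha\in(0,1]$. When $\mu$ lies on a geodesic segment, we save a power over the local bound for $\|\psi\|_{L^2(\mu)}$ for every $\alpha$, including the critical value $\alpha=1/2$. Hou and Huang obtained a saving for $\alpha>1/2$, and we improve their exponent throughout that range.

For every $\alpha\neq1/2$ we also save a power with no assumption on the support of $\mu$. For $\alpha<1/2$ the bound is $\la^{5/12-\alpha/3+\e}$, which extends the sup-norm bound of Iwaniec and Sarnak.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies how much of the $L^2$ mass of an arithmetic eigenfunction can be seen by a fractal measure of dimension at most one.

Let $M$ be a compact Riemannian surface, and let $e_\la$ be an $L^2$-normalized solution of $(\Delta+\la^2)e_\la=0$. Burq, G\'erard and Tzvetkov \cite{BGT07} proved that $\|e_\la\|_{L^2(\ell)}\lesssim\la^{1/4}$ on any smooth curve $\ell$. Eswarathasan and Pramanik \cite{EP22} and Gao, Miao and Xi \cite{GMX24} replaced arc length by more general measures. We say that a Borel measure $\mu$ has \emph{dimension} $\alpha$ if
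\begin{equation}\label{eq:dim}
\mu(B(x,r))\le C_\mu r^\alpha\qquad\text{for all $x$ and all $r>0$}.
\end{equation}
In our range of dimensions, their $L^2$ estimate is the following.

\begin{theorem}[\cite{EP22,GMX24}]
If $\mu$ has dimension $\alpha\in(0,1]$, then
\begin{equation}\label{eq:local}
\|e_\la\|_{L^2(\mu)}\lesssim_\e\la^{\gamma(\alpha)+\e},\qquad \gamma(\alpha)=\max\Big\{\frac{1-\alpha}2,\frac14\Big\}.
\end{equation}
The exponent $\gamma(\alpha)$ cannot be lowered on the round sphere.
\end{theorem}

The extremal functions concentrate at points when $\alpha<1/2$, and along geodesics when $\alpha>1/2$. At the critical dimension $\alpha=1/2$ both kinds occur.

\subsection{Measures on geodesics of arithmetic surfaces}
Let $X=\Gamma\backslash\BH$, where $\Gamma$ is the group of norm one units in a maximal or Eichler order of an indefinite quaternion division algebra over $\mathbb Q$. Let $\psi$ be an $L^2$-normalized Hecke--Maass form on $X$, with $\Delta\psi+(1/4+\la^2)\psi=0$ and $\la$ large.

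The bound $\|\psi\|_\infty\lesssim_\e\la^{5/12+\e}$ of Iwaniec and Sarnak \cite{IS95} improves \eqref{eq:local} when $\alpha<1/6$. Marshall \cite{Mar16} obtained $\la^{3/14+\e}$ for arc length on a geodesic segment. Call $\mu$ a measure of dimension $\alpha$ \emph{on} a unit speed geodesic $\ell:[0,1]\to X$ if $\mu=\ell_*\nu$, where $\nu$ has dimension $\alpha$. For such measures, Hou and Huang \cite[Theorem 1.2]{HH25} proved that
\begin{equation}\label{eq:HH}
\|\psi\|_{L^2(\mu)}\lesssim_\e\la^{\frac14-\frac{\alpha-1/2}{24(\alpha-1/2)+2}+\e},\qquad \tfrac12<\alpha\le1.
\end{equation}
Their saving tends to zero as $\alpha\to1/2$, and they left the critical case open. Our main result covers all dimensions, with a saving that is bounded away from zero.

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta_0>0$ with the following property. Let $\mu$ be a measure of dimension $\alpha\in(0,1]$ on a geodesic segment $\ell\subset X$ of unit length. Then
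\[
\|\psi\|_{L^2(\mu)}\lesssim_{\alpha,\e}\la^{\gamma(\alpha)-\delta(\alpha)+\e},
\]
where
\[
\delta(\alpha)=\begin{cases}
\max\{\delta_0,\frac{1-2\alpha}{12}\},&0<\alpha\le\frac12,\\[2pt]
\max\{\delta_0,\frac{2\alpha-1}{4}\},&\frac12\le\alpha\le\frac56,\\[2pt]
\frac16,&\frac56\le\alpha\le1.
\end{cases}
\]
The estimate is uniform in $\ell$, and depends on $\nu$ only through its constant in \eqref{eq:dim}.
\end{theorem}

This is stronger than \eqref{eq:HH} for every $\alpha\in(1/2,1]$. At $\alpha=1$, for instance, the exponent $3/14$ becomes $1/12$.

\subsection{Arbitrary measures}
Away from the critical dimension, the geodesic is not needed.

\begin{theorem}\label{thm:general}
Let $\mu$ be any Borel measure of dimension $\alpha$ on $X$. If $0<\alpha<1/2$, then
\begin{equation}\label{eq:small}
\|\psi\|_{L^2(\mu)}\lesssim_{\e}\la^{\frac5{12}-\frac\alpha3+\e}=\la^{\gamma(\alpha)-\frac{1-2\alpha}{12}+\e}.
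\end{equation}
If $1/2<\alpha\le1$, there is $\delta_1(\alpha)>0$ such that
\begin{equation}\label{eq:large}
\|\psi\|_{L^2(\mu)}\lesssim_\alpha\la^{\frac14-\delta_1(\alpha)}.
\end{equation}
The implied constants depend on $\mu$ only through $C_\mu$.
\end{theorem}

We know of no earlier power saving for arbitrary measures with $1/6\le\alpha\le1$. Through H\"older's inequality, the $L^4$ bound of Humphries and Khan \cite{HK25} and the $L^6$ bound of Hou and Huang \cite{HH26} give the exponents $\frac3{152}+\frac{2-\alpha}4$ and $\frac5{36}+\frac{2-\alpha}6$. Both exceed $\gamma(\alpha)$ in that range.

We do not obtain a saving at $\alpha=1/2$ for measures with arbitrary support, and we have not computed $\delta_0$ or $\delta_1(\alpha)$. The sup-norm conjecture of \cite{IS95} predicts the bound $\la^\e$ in every case.

The proofs use the amplification method of \cite{IS95}. The first difficulty is that a fractal measure may be carried almost into itself by many Hecke translations. We build the amplifier from small primes and compare it with its own high powers, in the spirit of Sarnak and Xue \cite{SX91}. This shows that no measure of small dimension can be close to Hecke invariant (Proposition \ref{prop:amp}(3)), and it already gives \eqref{eq:small}. The explicit exponents for $\alpha>1/2$ come from combining the amplifier with a dyadic form of the frequency decomposition in \cite{Mar16,HH25}.

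The remaining cases require cancellation in the integral of $e^{i\la d(x,gy)}$ against $\mu\times\mu$. On geodesics we find it by Vinogradov's bilinear method and a theorem of Orponen \cite{Orp23}. Cohen and Dyatlov \cite{CD26} have proved an uncertainty principle for nonlinear phases by a different route. Proposition \ref{prop:critical} is an estimate of the same kind, and we claim no priority for it. We include a proof because we need uniformity as $g\ell$ approaches $\ell$. For arbitrary measures we separate good and bad tubes, as Guth, Iosevich, Ou and Wang \cite{GIOW20} did for distance sets. Here we rely on Ren's quantitative form \cite{Ren23} of the radial projection theorem of Orponen, Shmerkin and Wang \cite{OSW24}.

Section \ref{sec:aux} collects estimates for fractal measures, and Section \ref{sec:amp} constructs the amplifier. Section \ref{sec:geo} bounds the integrals attached to a geodesic. Theorems \ref{thm:main} and \ref{thm:general} are proved in Sections \ref{sec:main} and \ref{sec:general}.

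\subsection{Notation}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. Implied constants may depend on $X$, $\alpha$, $\e$ and other fixed exponents. The constants $C$ and $c>0$ may change from line to line. We put $\widehat\sigma(\xi)=\int e^{-ix\cdot\xi}d\sigma(x)$, and $\nu^n$ is the $n$-fold product of $\nu$. A measure is \emph{$\alpha$-Frostman} if it has total mass at most $1$ and satisfies \eqref{eq:dim} with $C_\mu=1$.

\section{Frostman measures and auxiliary estimates}\label{sec:aux}

We begin by cutting a measure into pieces, each of which is spread out at its own scale.

\begin{lemma}\label{lem:stop}
Let $\mu$ be a measure of dimension $\alpha$ on $[-1,1]^d$ with $C_\mu\lesssim1$. Let $0<s<\alpha$, and let $r_1$ be a sufficiently small dyadic number. There are disjoint Borel sets $E_Q\subset Q$, indexed by distinct dyadic cubes of side $r_Q\in[r_1^{C_1},r_1]$, which cover all but $O(r_1)$ of the mass of $\mu$ and satisfy
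\[
\mu(E_Q)\ge r_Q^{d+1},\qquad \mu(E_Q\cap B(x,r))\lesssim(r/r_Q)^s\mu(E_Q)\quad\text{for all }x,r.
\]
Here $C_1$ depends only on $d$, $\alpha$ and $s$.
\end{lemma}

\begin{proof}
We remove the sets one at a time. Let $E$ be what remains. Stop if $\mu(E\cap Q)<r_1^{d+1}$ for every dyadic cube of side $r_1$. Otherwise choose a dyadic cube of side at most $r_1$ which maximizes $\mu(E\cap Q)r_Q^{-s}$, and put $E_Q=E\cap Q$. The maximum is at least $r_1^{d+1-s}$ and is $O(r_Q^{\alpha-s})$. This gives the lower bounds for $r_Q$ and $\mu(E_Q)$, and maximality gives the last inequality. No cube is chosen twice, so the process ends.
\end{proof}

\subsection{Sublevel set estimates}
For a Laurent polynomial $H$, let $\|H\|$ be the largest modulus of a coefficient. In bounded degree, $\|H_1H_2\|\sim\|H_1\|\|H_2\|$ by compactness.

\begin{lemma}\label{lem:sub}
Let $\nu$ be $\frac12$-Frostman on $[0,1]$, and let $H\ne0$ be a Laurent polynomial of degree at most $D$ in $e^{x_1},\dots,e^{x_n}$. Then $\nu^n\{|H|\le\tau\|H\|\}\lesssim_{n,D}\tau^c$ for $0<\tau<1$, where $c=c(n,D)>0$.
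\end{lemma}

\begin{proof}
For $n=1$, factoring $H$ shows that $e^{x_1}$ must lie within $O(\tau^{1/(2D)})$ of a root. For $n>1$, view $H$ as a Laurent polynomial in $e^{x_n}$. By induction, one of its coefficients has modulus at least $\tau^{1/2}\|H\|$ outside a set of measure $O(\tau^c)$. Now apply the case $n=1$.
\end{proof}

\begin{lemma}\label{lem:jac}
Let $\nu$ be a measure on an interval $I$ of length at most $2$, and let $m_\nu(r)$ be the supremum of the masses of intervals of length $r$. Let $K\ge2$, and let $u_1,\dots,u_n$ be real functions on $I$ with $|u_j'|,|u_j''|\le K$. Let $\cU\subset I^n$ be the set on which
\[
|\det(u_j'(x_i))_{i,j\le k}|\ge K^{-1}\qquad\text{for all }k\le n.
\]
If $0<\delta_1\le\dots\le\delta_n$ and $w\in\BR^n$, then
\[
\nu^n\Big\{\mathbf x\in\cU:\Big|\sum_{i\le n}u_j(x_i)-w_j\Big|\le\delta_j\text{ for all }j\Big\}\lesssim_nK^{C(n)}\prod_{j\le n}m_\nu(\delta_j).
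\]
\end{lemma}

\begin{proof}
Cut $I^n$ into cubes of side $K^{-C}$, with $C$ large in terms of $n$, and fix a cube which meets $\cU$. On this cube, for each $k$, the differential of $(x_1,\dots,x_k)\mapsto(\sum_{i\le k}u_j(x_i))_{j\le k}$ is within $O(K^{1-C})$ of a fixed matrix whose inverse has norm $O(K^k)$. So the map has an inverse with Lipschitz constant $O(K^k)$. Once $x_{k+1},\dots,x_n$ are given, the first $k$ conditions therefore confine $x_k$ to an interval of length $O(K^k\delta_k)$. Integrate in $x_1,x_2,\dots,x_n$ in this order, and sum over the cubes.
\end{proof}

\subsection{Bilinear and energy estimates}
We need two known results. The first is the double large sieve. It is usually stated for discrete measures, and the general case follows by approximation.

\begin{lemma}[{\cite[Lemma 2.4]{BI86}}]\label{lem:dls}
Let $\sigma$ and $\tau$ be complex measures on $\prod_{j\le n}[-A_j,A_j]$ and $\prod_{j\le n}[-B_j,B_j]$. Then
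\begin{multline*}
\Big|\iint e^{iu\cdot v}d\sigma(u)d\tau(v)\Big|^2\lesssim_n\prod_{j\le n}(1+A_jB_j)\\
\times(|\sigma|\times|\sigma|)\{|u_j-u_j'|\le B_j^{-1}\ \forall j\}\cdot(|\tau|\times|\tau|)\{|v_j-v_j'|\le A_j^{-1}\ \forall j\}.
\end{multline*}
\end{lemma}

\begin{theorem}[{\cite[Theorem 1.1]{Orp23}}]
There is $\e_0\in(0,1)$ such that every $\frac12$-Frostman measure $\sigma$ on the parabola $\{(z,z^2):|z|\le1\}$ satisfies $\int_{|\xi|\le R}|\widehat\sigma(\xi)|^6d\xi\lesssim R^{1-\e_0}$ for $R\ge1$.
\end{theorem}

We use it in the following form, which comes from rescaling and applying Plancherel's theorem to $\sigma*\sigma*\sigma$. If $\nu$ is a measure on $[-2,2]$ with $\nu(B(z,r))\le Mr^{1/2}$ for all $z,r$, then for $0<\delta<1$,
\begin{equation}\label{eq:orp}
\nu^6\Big\{\Big|\sum_{i\le3}(z_i^j-z_{i+3}^j)\Big|\le C\delta\text{ for }j=1,2\Big\}\lesssim_C M^6\delta^{1+\e_0}.
\end{equation}

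\section{Maass forms and the amplifier}\label{sec:amp}

\subsection{Arithmetic hyperbolic surfaces}
Let $R$ be the order which defines $X$. We regard it as a lattice in $M_2(\BR)$. The determinant and the trace are integers on $R$, and every nonzero element of the division algebra $\mathbb QR$ has nonzero determinant. Let $R(n)$ be the set of elements of determinant $n$, so that $\Gamma=R(1)$. For $\gamma\in R(n)$ put $\tilde\gamma=\gamma/\sqrt n\in G=\mathrm{SL}(2,\BR)$. The Hecke operators are
\[
T_nF(z)=n^{-1/2}\sum_{\gamma\in R(1)\backslash R(n)}F(\gamma z).
\]
For indices prime to an integer $q=q(R)$, they are self-adjoint and satisfy
\begin{equation}\label{eq:hecke}
T_mT_n=\sum_{d\mid(m,n)}T_{mn/d^2};
\end{equation}
see \cite{IS95}. We use only such indices. Write $T_n\psi=\la(n)\psi$. We may assume that $\psi$ is real.

Fix a closed disc $Y\subset\BH$ which contains the $3$-neighborhood of a fundamental domain. We lift all measures and geodesic segments to $Y$, and normalize the measures to be Frostman. The set $\Omega=\{g\in G:d(Y,gY)\le1\}$ is compact. On $G$ we use the distance given by a matrix norm.

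By a \emph{curve} we mean a union of $O(1)$ arcs of length $O(1)$ in a fixed compact subset of $G$. The $\rho$-neighborhood of a curve $\cC$ is denoted by $\cC_\rho$. Let $a(s)=\operatorname{diag}(e^{s/2},e^{-s/2})$ and $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. A geodesic which passes near $Y$ has the form $\ell(s)=g_0a(s)i$ with $g_0$ bounded. We attach to it the curve
\[
\cC(\ell)=g_0\{\pm a(s),\ \pm wa(s):|s|\le C\}g_0^{-1}.
\]
Here $C$ is so large that $\cC(\ell)$ contains every element within distance $1$ of $\Omega$ which preserves $\ell(\BR)$.

\subsection{Spherical functions}
Let $\varphi_t(x,y)$ be the spherical function with spectral parameter $t$. It is even in $t$ and depends only on $r=d(x,y)$. In terms of the Poisson kernel $\sP(x,\zeta)=\operatorname{Im}x/|x-\zeta|^2$ we have \cite{Hel84}
\begin{equation}\label{eq:poisson}
\varphi_t(x,y)=\frac1\pi\int_\BR \sP(x,\zeta)^{\frac12+it}\,\sP(y,\zeta)^{\frac12-it}\,d\zeta.
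\end{equation}
Also $|\varphi_t|\le1$, and for $1/t\le r\lesssim1$ we have \cite[Theorem 2.1]{ST78}
\begin{equation}\label{eq:asymp}
\varphi_t(x,y)=\Big(\frac2{\pi t\sinh r}\Big)^{1/2}\cos\Big(tr-\frac\pi4\Big)+O((tr)^{-3/2}).
\end{equation}

Fix a Paley--Wiener function $h$ which is nonnegative on $\BR$ and has $h(0)=1$. Let $k^0$ be the real point-pair invariant with Harish-Chandra transform $h_\la(t)=h(t-\la)+h(-t-\la)$. We choose $h$ so that $k^0$ is supported in $d(x,y)\le1/2$. Then $k=k^0*k^0$ is supported in $d(x,y)\le1$, and
\begin{equation}\label{eq:k}
k(x,y)=\frac1{2\pi}\int_0^\infty h_\la(t)^2\varphi_t(x,y)\,t\tanh(\pi t)\,dt\lesssim\la(1+\la d(x,y))^{-1/2}.
\end{equation}
For a complex measure $\sigma$ on $Y$, define
\[
I(\sigma,g)=\iint k(x,gy)\,d\sigma(x)\,d\overline\sigma(y).
\]
This vanishes for $g\notin\Omega$. It equals $\langle u\circ g,u\rangle_{L^2(\BH)}$ with $u=k^0*\sigma$, so $|I(\sigma,g)|\le I(\sigma,e)$.

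\subsection{Hecke returns}
We count returns for all determinants at once. For square determinants we use the separation of rational points on a quadric, a device familiar from intrinsic Diophantine approximation; see for example \cite{KM15}.

\begin{lemma}\label{lem:count}
Let $\theta\in\{1,2\}$, $L\ge1$ and $0<\rho\lesssim1$, and let $\cC$ be a curve. The number of $\gamma\in R$ such that $\det\gamma$ is a $\theta$-th power in $[1,L^2]$ and $\tilde\gamma\in\cC_\rho$ is
\[
\lesssim L^{4-\theta}(L^{-1}+L\rho^2)\log2L.
\]
\end{lemma}

\begin{proof}
For $M\ge1$, the set $\cC_\rho$ is covered by $O(M+M^3\rho^2)$ balls of radius $1/M$. If $\tilde\gamma$ lies in a given ball of radius $1/L$, then the lattice point $\gamma$ lies within $O(1)$ of a segment of length $O(L)$. There are $O(L)$ such points, which settles the case $\theta=1$.

Let $\theta=2$. Then $\gamma$ is a positive integer multiple of a primitive element $\gamma_1$ with $\det\gamma_1=m_1^2$. Suppose that $m_1\in[M,2M)$ with $M$ dyadic, so that there are at most $L/M$ multiples. If $\gamma_2$ is another such primitive element, then $\gamma_1/m_1\ne\gamma_2/m_2$. Hence
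\[
\det\Big(\frac{\gamma_1}{m_1}-\frac{\gamma_2}{m_2}\Big)=2-\frac{\det(\gamma_1+\gamma_2)-m_1^2-m_2^2}{m_1m_2}
\]
is nonzero, and its modulus is at least $1/(4M^2)$. The points $\tilde\gamma_1$ are therefore $c/M$-separated. The total number is $\lesssim\sum_{M\le L}(L/M)(M+M^3\rho^2)$.
\end{proof}

\subsection{Amplification inequality}

\begin{proposition}\label{prop:amp}
Let $\e>0$ and $1\le L\le\la$. There is a positive measure $\omega$ on $\Omega$ with the following properties.
\begin{enumerate}
\item For every complex measure $\sigma$ on $Y$,
\[
\Big|\int\psi\,d\sigma\Big|^2\lesssim\int|I(\sigma,g)|\,d\omega(g).
\]
\item For every curve $\cC$ and $0<\rho\lesssim1$, we have $\omega(\cC_\rho)\lesssim\la^\e(L^{-1/2}+L\rho^2)$. In particular $\omega(\Omega)\lesssim\la^\e L$.
\item If $\mu$ is $\alpha$-Frostman on $Y$, $\|f\|_{L^2(\mu)}\le1$ and $\la^{-1}\le\rho\le1$, then
\[
\int\iint_{d(x,gy)\le\rho}|f(x)f(y)|\,d\mu(x)d\mu(y)\,d\omega(g)\lesssim\la^\e\big(L^{-1/2}(\rho^\alpha+\rho^{1/2})+L\rho^2\big).
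\]
\end{enumerate}
\end{proposition}

\begin{proof}
To a finite sum $T=\sum y_nT_n$ with $y_n\ge0$ we attach the measure
\[
\omega_T=\sum_ny_nn^{-1/2}\sum_{\gamma\in R(n)}\delta_{\tilde\gamma}.
\]
Let $u$ be bounded and compactly supported on $\BH$, and put $U=2^{-1/2}\sum_{\gamma\in\Gamma}u\circ\gamma$. Unfolding gives
\begin{equation}\label{eq:unfold}
\langle TU,U\rangle_{L^2(X)}=\int\langle u\circ g,u\rangle_{L^2(\BH)}\,d\omega_T(g).
\end{equation}
We write $T\preceq T'$ when the coefficients satisfy $y_n\le y_n'$ for all $n$.

Let $P=\la^{\e/10}$. For each prime $p\in[P,2P]$ we have $\la(p)^2-\la(p^2)=1$. So there are $\theta\in\{1,2\}$ and a set $\cP$ of $N\gtrsim P/\log P$ such primes on which $\la(p^\theta)$ has constant sign and modulus at least $1/2$. Put
\[
\cT=\frac1N\sum_{p\in\cP}T_{p^\theta},\qquad L_i=P^{\theta i}.
\]
Let $j\ge1$ be the least integer with $L_j\ge L$, and let $\omega$ be the restriction of $\omega_{\cT^{2j}}$ to $\Omega$. All powers of $\cT$ below have exponent $O(1/\e)$. In this proof $\lessapprox$ hides powers of $\log\la$.

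For (1), take $u=k^0*\sigma$. Then $|\langle\cT^jU,\psi\rangle|\ge2^{-j}|\int\psi\,d\sigma|$. The left side is at most $\|\cT^jU\|$, whose square is given by \eqref{eq:unfold}.

Next let $W_i=N^{-i}\sum_mT_{m^\theta}$, where $m$ runs over the products of $i$ primes from $\cP$, with repetitions allowed. We claim that
\begin{equation}\label{eq:W}
W_i\preceq\cT^i,\qquad \cT^{2l}\preceq C_l\sum_{i=0}^{2l}N^{-l+i/2}W_i.
\end{equation}
By \eqref{eq:hecke}, $T_{p^\theta}^a$ is a combination of the $T_{p^{\theta b}}$ with $0\le b\le a$. The coefficients are nonnegative and $O_a(1)$, and the coefficient for $b=a$ is $1$. This gives the first relation. Suppose now that $T_{m^\theta}$ occurs in $T_{p_1^\theta}\cdots T_{p_{2l}^\theta}$, where $m$ has $i$ prime factors. Then $m$ divides $p_1\cdots p_{2l}$, and each entry of the tuple which does not divide $m$ occurs at least twice. There are $O(N^{l-i/2})$ such tuples, which gives the second relation.

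Each $\gamma$ has weight $\lessapprox P^{-i}L_{i/2}^{-1}=L_{i/2}^{\theta-4}$ in $\omega_{W_i}$. So Lemma \ref{lem:count} gives
\begin{equation}\label{eq:Wcount}
\omega_{W_i}(\cC_\rho)\lessapprox L_{i/2}^{-1}+L_{i/2}\rho^2.
\end{equation}
With \eqref{eq:W} this yields $\omega(\cC_\rho)\lessapprox P^{-j}+L_j\rho^2$. Since $P^{-j}\le L^{-1/2}$ and $L_j\le P^2L$, we obtain (2).

For (3), let $E(g,\rho)$ be the inner double integral, and take $u(z)=\rho^{-1}\int_{B(z,\rho)}|f|\,d\mu$. Then
\[
E(g,\rho)\lesssim\langle u\circ g,u\rangle\lesssim E(g,2\rho).
\]
By the spectral theorem, $M_i:=\langle\cT^iU,U\rangle=\int s^i\,dm(s)$ for a positive measure $m$ on $\BR$. We must bound $M_{2j}$. Schur's test gives $M_0\lesssim\|u\|_2^2\lesssim\rho^\alpha$.

Let $l\ge j$ be the least integer with $L_l\ge1/\rho$. For fixed $x$ and $y$, the condition $d(x,gy)\le2\rho$ puts $g$ within $O(\rho)$ of a circle. Since $\|f\|_{L^1(\mu)}\le1$, \eqref{eq:Wcount} gives $\langle W_{2l}U,U\rangle\lessapprox L_l\rho^2$. Since $u\ge0$, the two relations in \eqref{eq:W} give
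\[
M_{2l}\le C\langle W_{2l}U,U\rangle+C\sum_{i<2l}N^{-l+i/2}M_i.
\]
By Young's inequality, $C\sum_{i<2l}N^{-l+i/2}|s|^i\le\frac12s^{2l}+C'N^{-l}$. It follows that
\[
M_{2l}\lessapprox P^{-l}M_0+L_l\rho^2\le L_l^{-1/2}M_0+L_l\rho^2.
\]
Finally, $(P^{\theta/2}s^2)^j\le1+(P^{\theta/2}s^2)^l$, so
\[
L_j^{1/2}M_{2j}\le M_0+L_l^{1/2}M_{2l}\lessapprox\rho^\alpha+L_l^{3/2}\rho^2.
\]
As $L_l\le\max(L_j,P^2/\rho)$, this proves (3).
\end{proof}

We shall use Proposition \ref{prop:amp} mainly through the next statement.

\begin{proposition}\label{prop:crit}
Let $\mu$ be $\alpha$-Frostman on $Y$.
\begin{enumerate}
\item If $\alpha\le1/2$, then $\|\psi\|_{L^2(\mu)}^2\lesssim\la^{5/6-2\alpha/3+\e}$.
\item Let $\alpha\ge1/2$ and $14\le L\le\la$, and let $\cC$ be a curve. Suppose that
\begin{equation}\label{eq:J}
J:=\int_{D_2}\int_{D_1}\varphi_t(x,gy)f_1(x)f_2(y)\,d\mu(x)d\mu(y)\lesssim\la^{-1/2}L^{-6}
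\end{equation}
for all $g\in\Omega\setminus\cC_{1/L}$, all $t\in[\la/2,2\la]$, all discs $D_1,D_2$ of radius $1/L$ with $d(D_1,gD_2)\ge10/L$, and all $f_1,f_2$ in the unit ball of $L^2(\mu)$. Then
\[
\|\psi\|_{L^2(\mu)}^2\lesssim\la^{1/2+\e}L^{-1/2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By duality it suffices to bound $\int|I(f\mu,g)|\,d\omega(g)$ when $\|f\|_{L^2(\mu)}=1$. Let $\la^{-1}\le\rho_0\le1$. We decompose $d(x,gy)$ dyadically and use \eqref{eq:k} and Proposition \ref{prop:amp}(3). The region $d(x,gy)\le\rho_0$, with absolute values inside the integral, then contributes
\begin{equation}\label{eq:near}
\lesssim\la^{1/2+\e}\big(L^{-1/2}(1+\la^{1/2-\alpha})+L\rho_0^{3/2}\big).
\end{equation}
For (1), take $\rho_0=1$ and $L=\la^{(1-2\alpha)/3}$.

For (2), Schur's test gives $|I(f\mu,g)|\le I(f\mu,e)\lesssim\la^{1/2}\log\la$. By Proposition \ref{prop:amp}(2), the elements $g\in\cC_{1/L}$ make an acceptable contribution. For the other $g$, partition $Y$ into $O(L^2)$ sets, each lying in a disc of radius $1/L$. The pairs of discs with $d(D_1,gD_2)<10/L$ are covered by \eqref{eq:near} with $\rho_0=14/L$. By \eqref{eq:k}, \eqref{eq:J} and the rapid decay of $h$, each remaining pair contributes $O(\la^{1/2}L^{-6})$ to $I(f\mu,g)$. There are $O(L^4)$ pairs, and $\omega(\Omega)\lesssim\la^\e L$.
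\end{proof}

\section{Estimates of integrals along geodesics}\label{sec:geo}

In this section $\cC=\cC(\ell)$, and we identify a measure on $\BR$ with its image under $\ell$. The estimates do not involve $\Gamma$. After conjugating by the bounded element $g_0$, we may therefore take $\ell(s)=ie^s$.

\subsection{Bounding $I(\sigma,g)$ for localized frequencies}
Put
\[
W(\xi)=(1+|\xi-\la|)^{-1/2}(1+|\xi+\la|)^{-1/2}.
\]
Part (2) of the next lemma is a form of \cite[Proposition 3.7]{Mar16}.

\begin{lemma}\label{lem:freq}
Let $\sigma$ be a complex measure on $[-2,2]$.
\begin{enumerate}
\item We have $I(\sigma,e)\lesssim\la\int|\widehat\sigma(\xi)|^2W(\xi)\,d\xi$.
\item Let $1\le\beta\le\la$ and $\rho=\la^\e(\beta/\la)^{1/2}$. Suppose that $d\sigma=e^{\pm i\la s}m(s)\,ds$, where $m\in C_c^\infty(-2,2)$ and $m^{(j)}\lesssim_j\beta^{j+1}$ for $j\ge0$. Then $I(\sigma,g)\lesssim\la^{-10}$ unless $d(g,\cC)\lesssim\rho$.
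\end{enumerate}
\end{lemma}

\begin{proof}
We have $\sP(ie^s,\zeta)^{-1}=2|\zeta|\cosh(s-\log|\zeta|)$. So \eqref{eq:poisson} gives $\iint\varphi_t\,d\sigma\,d\overline\sigma=\pi^{-1}\|c_t*\sigma\|_2^2$, where $c_t(s)=(\cosh s)^{-z}$ and $z=\frac12+it$. The beta integral gives
\[
\widehat{c_t}(\xi)=2^{z-1}\Gamma(\tfrac{z+i\xi}2)\Gamma(\tfrac{z-i\xi}2)/\Gamma(z).
\]
By Stirling's formula,
\[
|\widehat{c_t}(\xi)|^2\lesssim(1+|\xi-t|)^{-1/2}(1+|\xi+t|)^{-1/2}\le(1+|t-\la|)W(\xi).
\]
Now (1) follows from \eqref{eq:k}.

For (2), we may assume that the sign is $+$ and that $\rho$ is small. We may also restrict \eqref{eq:k} to $|t-\la|\le\la^\e$. Put $v_\pm(\zeta)=\int \sP(ie^s,\zeta)^{1/2\pm it}d\sigma(s)$. The phases of $v_+$ and $v_-$ have $s$-derivatives
\[
\la-t+\frac{2t\zeta^2}{e^{2s}+\zeta^2}\qquad\text{and}\qquad\la-t+\frac{2te^{2s}}{e^{2s}+\zeta^2}.
\]
For $|\zeta|\ge\rho$, the first is $\sim\la\min(\zeta^2,1)\ge\la^{2\e}\beta$, and its derivatives are $O(\la\min(\zeta^2,1))$. Integration by parts shows that $v_+$ is $O(\la^{-N})$ in $L^2(|\zeta|\ge\rho)$ for every $N$. In the same way, $v_-$ is $O(\la^{-N})$ in $L^2(|\zeta|\le1/\rho)$.

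Since $\sP(gy,\zeta)=\sP(y,g^{-1}\zeta)|(g^{-1})'(\zeta)|$, formula \eqref{eq:poisson} gives, for either sign,
\[
\Big|\iint\varphi_t(x,gy)\,d\sigma(x)d\overline\sigma(y)\Big|\le\int|v_\pm(\zeta)v_\pm(g^{-1}\zeta)|\,|(g^{-1})'(\zeta)|^{1/2}d\zeta.
\]
So the left side is negligible unless each of the sets $\{|\zeta|\le\rho\}$ and $\{|\zeta|\ge1/\rho\}$ meets its image under $g$. As $g$ is bounded, this forces both off-diagonal entries of $g$ to be $O(\rho)$.
\end{proof}

\subsection{Bounding $J$ at the critical dimension}

\begin{proposition}\label{prop:critical}
There is an absolute constant $\eta>0$ such that \eqref{eq:J} holds with $L=\la^\eta$ and $\cC=\cC(\ell)$, whenever $\mu=\ell_*\nu$ and $\nu$ is $\frac12$-Frostman on $[0,1]$.
\end{proposition}

Fix $g,t,D_1,D_2$ as in \eqref{eq:J}. Let $I_1,I_2\subset[0,1]$ be the intervals which $\ell$ maps into $D_1,D_2$, and put
\[
\Phi(x,y)=d(\ell(x),g\ell(y)).
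\]
On the $1/L$-neighborhood of $I_1\times I_2$ we have $\Phi\ge8/L$. So each fixed derivative of $\Phi$ or of $(\sinh\Phi)^{-1/2}$ is $O(L^C)$ there. We first show that $\Phi$ is nondegenerate to every order. Let
\[
\Delta_n(x_1,\dots,x_n;y)=\det\Big(\frac1{j!}\,\partial_x\partial_y^j\Phi(x_i,y)\Big)_{1\le i,j\le n}.
\]

\begin{lemma}\label{lem:rank}
For each $n$ there are $C,c>0$ such that, for $K\ge2$, the subset of $I_1^n\times I_2$ on which $|\Delta_n|<1/K$ has $\nu^{n+1}$-measure $O(L^CK^{-c})$.
\end{lemma}

\begin{proof}
Write $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. Then
\[
F(x,y):=\cosh\Phi=\tfrac12\big(a^2e^{y-x}+b^2e^{-x-y}+c^2e^{x+y}+d^2e^{x-y}\big).
\]
We have $FF_{xy}-F_xF_y=-(ad+bc)$, from which
\[
\Phi_{xy}=-\frac{p_1(x)p_2(y)}{(F^2-1)^{3/2}},\qquad p_1=abe^{-x}+cde^x,\quad p_2=ace^y+bde^{-y}.
\]
One of $|ad|$ and $|bc|$ is at least $1/2$. Since $g$ is bounded and $d(g,\cC)\gtrsim1/L$, it follows that $\|p_1\|,\|p_2\|\gtrsim1/L$.

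The Wronskian in $y$ of the functions $(F(x_i,y)^2-1)^{-3/2}$, $i\le n$, has the form
\[
H_g(x_1,\dots,x_n,y)\prod_{i\le n}(F(x_i,y)^2-1)^{-n-1/2}.
\]
Here $H_g$ is a Laurent polynomial in $e^{x_1},\dots,e^{x_n},e^y$ of degree $O_n(1)$, with coefficients continuous in $g$. As $F$ is bounded,
\[
|\Delta_n|\gtrsim|p_1(x_1)\cdots p_1(x_n)\,p_2(y)^nH_g|.
\]
By Lemma \ref{lem:sub} and compactness, it suffices to show that $H_g\ne0$ for every $g\in G$.

Let $g\ell(y_x)$ be the point of $g\ell(\BR)$ nearest to $\ell(x)$, and let $h_x$ be the distance between them. Then $F(x,y)=\cosh h_x\cosh(y-y_x)$. The complex zeros of $F(x,\cdot)^2-1$ are therefore
\[
y_x\pm i\arccos(1/\cosh h_x)+i\pi\mathbb Z.
\]
Any one of these determines $\ell(x)$ up to reflection in $g\ell(\BR)$. So we can choose $x_1,\dots,x_n$ for which the zero sets are disjoint. A linear relation among the functions $(F(x_i,\cdot)^2-1)^{-3/2}$ can be continued analytically towards a zero of $F(x_i,\cdot)^2-1$, and this shows that its $i$-th coefficient vanishes. These analytic functions are thus linearly independent, and their Wronskian is not identically zero.
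\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:critical}]
Put $c_0=\e_0/30$, with $\e_0$ as in \eqref{eq:orp}. In Step 3 we choose a small absolute constant $b>0$, and we put $n_0=\lceil1/b\rceil\ge3$. Let $K=\la^\kappa$. We take $\kappa$ small in terms of $c_0$ and $n_0$, and then $\eta$ small in terms of $\kappa$. The exponents $C$ and $c$ below do not depend on $\kappa$ or $\eta$.

We shall prove that if $|f_1|,|f_2|\le1$, then
\begin{equation}\label{eq:S}
S:=\int_{I_2}\int_{I_1}e^{it\Phi(x,y)}(\sinh\Phi(x,y))^{-1/2}f_1(x)f_2(y)\,d\nu(x)d\nu(y)\lesssim L^CK^{-c}.
\end{equation}
This is enough. Indeed, if $f_1,f_2$ are only in the unit ball of $L^2(\nu)$, the parts where they exceed $L^7$ in modulus have $L^1$ norm at most $L^{-7}$. Hence $S\lesssim L^{C+14}K^{-c}+L^{1/2-7}\lesssim L^{-6}$, and \eqref{eq:J} follows from \eqref{eq:asymp}.

\smallskip
\emph{Step 1: base points.} For $y_0\in I_2$ put $u_j(x)=\partial_y^j\Phi(x,y_0)/j!$. Let $\cU_n(y_0)\subset I_1^n$ be the corresponding set in Lemma \ref{lem:jac}. By Lemma \ref{lem:rank} and Chebyshev's inequality, all $y_0$ outside a set of $\nu$-measure $O(K^{-c})$ satisfy
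\begin{equation}\label{eq:good}
\nu^n(I_1^n\setminus\cU_n(y_0))\lesssim K^{-c}\qquad\text{for all }n\le n_0.
\end{equation}
Call these points \emph{good}. The other points contribute $O(L^{1/2}K^{-c})$ to $S$.

\smallskip
\emph{Step 2: a short interval.} Let $1\le n\le n_0$ and $t^{-1/n}\le r\le t^{-1/(n+1)}$. Put $t_j=tr^j$, so that $t_1\ge\dots\ge t_n\ge1$. Let $E$ be a set of good points of diameter at most $r$, and let $S_E$ be the part of $S$ with $y\in E$. Fix $y_0\in E$ and a positive number $m\ge\nu(E)$. Let $\bar\nu$ be the image of $m^{-1}\nu|_E$ under $y\mapsto z=(y-y_0)/r$. For $l\le n_0$ and $\cV\subset[-1,1]^l$, put $Z_j(\mathbf z)=\sum_{i\le l}z_i^j$ and
\[
\cE=\bar\nu^{2l}\{(\mathbf z,\mathbf z')\in\cV\times\cV:|Z_j(\mathbf z)-Z_j(\mathbf z')|\le t_j^{-1}\text{ for all }j\le n\}.
\]
We claim that
\begin{equation}\label{eq:basic}
\Big(\frac{|S_E|}{L^Cm}\Big)^{nl}\lesssim K^{-c}+\bar\nu^l(\cV^c)+K^C\Big(\cE\prod_{j\le n}t_j^{1/2}\Big)^{1/2}.
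\end{equation}

By Taylor's formula, $t\Phi(x,y)$ equals $t\Phi(x,y_0)+\sum_{j\le n}t_ju_j(x)z^j$ plus a remainder. Since $tr^{n+1}\le1$, the first two $z$-derivatives of the remainder are $O(L^C)$ for $|z|\le2$. Absorb the remainder into the amplitude, multiply by a cutoff in $z$, and expand in a Fourier series in $z$. The coefficients are functions of $x$ whose sup norms have sum $O(L^C)$. So it suffices to bound $|\bar S|^{nl}$, where
\[
\bar S=\iint e^{i\sum_jt_ju_j(x)z^j}g_1(x)g_2(z)\,d\nu(x)d\bar\nu(z),\qquad|g_1|\le1_{I_1},\quad|g_2|\le1.
\]
Apply H\"older's inequality in $z$ with exponent $n$, and then in $\mathbf x=(x_1,\dots,x_n)$ with exponent $l$. Writing $U_j(\mathbf x)=\sum_{i\le n}u_j(x_i)$, we obtain
\[
|\bar S|^{nl}\le\Big|\iint e^{i\sum_jt_jU_j(\mathbf x)Z_j(\mathbf z)}G_1(\mathbf x)G_2(\mathbf z)\,d\nu^n(\mathbf x)d\bar\nu^l(\mathbf z)\Big|
\]
for some $|G_1|\le1_{I_1^n}$ and $|G_2|\le1$. By \eqref{eq:good}, restricting to $\cU_n(y_0)\times\cV$ costs the first two terms in \eqref{eq:basic}. To the rest we apply Lemma \ref{lem:dls}, with the vectors $(U_j)$ and $(t_jZ_j)$. The first factor there is $O(L^C\prod t_j)$. The second is $O(K^C\prod t_j^{-1/2})$ by Lemma \ref{lem:jac}, and the third is at most $\cE$. This proves \eqref{eq:basic}.

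\smallskip
\emph{Step 3: light points.} Let $\rho$ be $t^{-1/3}$ or $t^{-2/3}$. Call $y$ \emph{$\rho$-light} if $\nu(B(y,\rho))\le t^{-c_0}\rho^{1/2}$. The restriction $\nu'$ of $\nu$ to any set of good $\rho$-light points satisfies
\begin{equation}\label{eq:light}
m_{\nu'}(s)\le t^{-c_0/2}s^{1/2}\qquad\text{for }t^{-c_0}\rho\le s<\rho.
\end{equation}
Apply Lemma \ref{lem:stop} to $\nu'$ with exponent $1/4$ and $r_1\in(t^{-b}/2,t^{-b}]$. The uncovered part contributes $O(L^{1/2}t^{-b})$ to $S$. For each piece we use Step 2 with $E=E_Q$, $r=r_Q$ and $m=\nu'(E_Q)\ge r^2$. The integer $n$ attached to $r$ is at most $n_0$. Take $l=n$, and let $\cV$ consist of the tuples whose entries are $1/K$-separated. Lemma \ref{lem:stop} gives $\bar\nu^n(\cV^c)\lesssim K^{-1/4}$.

For the functions $z,z^2,\dots,z^n$, the determinants in Lemma \ref{lem:jac} are multiples of Vandermonde determinants. They are at least $K^{-n^2}$ on $\cV$. Hence
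\[
\cE\lesssim K^C\prod_{j\le n}r^{-2}m_{\nu'}(r/t_j).
\]
Each factor is $O(r^{-2}t_j^{-1/2})$. The lengths $r/t_j$ form a geometric progression with ratio $1/r\le r_1^{-C_1}$, which starts at $1/t$ and ends at or above $r^2$. We choose $b$ so small that at least $6/c_0$ of these lengths lie in the range of \eqref{eq:light}. As $r^{-n}\le t$, we get
\[
\cE\prod_{j\le n}t_j^{1/2}\lesssim K^Cr^{-2n}t^{-3}\le K^Ct^{-1}.
\]
Thus $S_E\lesssim L^CK^{-c}m$, and we can sum over the pieces.

\smallskip
\emph{Step 4: the remaining points.} Put $\delta=t^{-1/3}$. The good points not yet treated satisfy
\begin{equation}\label{eq:heavy}
\nu(B(y,\delta))>t^{-c_0}\delta^{1/2},\qquad\nu(B(y,\delta^2))>t^{-c_0}\delta.
\end{equation}
Divide them into sets $E$ by a partition of $I_2$ into intervals of length $\delta$. We use Step 2 with $r=\delta$, $n=2$, $l=3$, $\cV=[-1,1]^3$ and $m=\nu(B(y_0,2\delta))$. The numbers $m$ have sum $O(1)$, and $(t_1,t_2)=(\delta^{-2},\delta^{-1})$.

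Let $\nu^*\ge\bar\nu$ be the image of $m^{-1}\nu|_{B(y_0,2\delta)}$ in the variable $z$. The first inequality in \eqref{eq:heavy} gives $\nu^*(B(z,s))\lesssim t^{c_0}s^{1/2}$ for all $z$ and $s$. If $z$ comes from a point of $E$, the second gives
\begin{equation}\label{eq:ratio}
\nu^*(B(z,3\delta^2))\lesssim t^{c_0}\delta^{1/2}\nu^*(B(z,\delta)).
\end{equation}
In the definition of $\cE$, fix every variable except $z_1$. The admissible values of $z_1$ lie in an interval of length $2\delta^2$. If $z$ is one of them, then every point of $B(z,\delta)$ satisfies both conditions up to an error $O(\delta)$. So \eqref{eq:ratio} and \eqref{eq:orp} give
\[
\cE\,(t_1t_2)^{1/2}\lesssim t^{c_0}\delta^{1/2}\cdot t^{6c_0}\delta^{1+\e_0}\cdot\delta^{-3/2}=t^{-3c_0}.
\]
Again $S_E\lesssim L^CK^{-c}m$ by \eqref{eq:basic}. This completes the proof of \eqref{eq:S}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

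We first prove the explicit bound for $\alpha>1/2$, which is
\begin{equation}\label{eq:explicit}
\|\psi\|_{L^2(\mu)}^2\lesssim\la^\e(\la^{1-\alpha}+\la^{1/6}).
\end{equation}
Let $\sigma=f\nu$ with $\|f\|_{L^2(\nu)}=1$. Schur's test, applied to the kernel $\beta(1+\beta|s-s'|)^{-2}$, gives
\begin{equation}\label{eq:window}
\int_{|\xi-\xi_0|\le\beta}|\widehat\sigma(\xi)|^2d\xi\lesssim\beta^{1-\alpha}\qquad\text{for }\beta\ge1,\ \xi_0\in\BR.
\end{equation}
Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For dyadic $1\le\beta\le\la/4$, put
\[
\chi_\beta^\pm(\xi)=\chi\Big(\frac{\xi\mp\la}\beta\Big)-\chi\Big(\frac{2(\xi\mp\la)}\beta\Big),
\]
omitting the second term when $\beta=1$. Let $\sigma_\beta^\pm$ be the product of $\chi$ and the inverse Fourier transform of $\chi_\beta^\pm\widehat\sigma$, and let $\sigma_\infty=\sigma-\sum_{\beta,\pm}\sigma_\beta^\pm$. Since $\sigma=\chi\sigma$, the measure $\sigma_\infty$ has the same form, with a bounded multiplier which vanishes within $\la/8$ of $\pm\la$.

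We have $W(\xi+\xi')\le(1+|\xi'|)W(\xi)$, so convolution with $\widehat\chi$ is bounded on $L^2(W)$. Lemma \ref{lem:freq}(1) and \eqref{eq:window} therefore give
\[
I(\sigma_\beta^\pm,e)\lesssim\la^{1/2}\beta^{1/2-\alpha},\qquad I(\sigma_\infty,e)\lesssim\la^{1-\alpha}.
\]
Proposition \ref{prop:amp} with $L=1$ shows that $|\int\psi\,d\sigma_\infty|^2\lesssim\la^{1-\alpha+\e}$. The measures $\sigma_\beta^\pm$ satisfy the hypothesis of Lemma \ref{lem:freq}(2). Taking $L=(\la/\beta)^{2/3}$ in Proposition \ref{prop:amp}, we find
\[
\Big|\int\psi\,d\sigma_\beta^\pm\Big|^2\lesssim\la^\e\Big(L^{-1/2}+\frac{L\beta}\la\Big)\la^{1/2}\beta^{1/2-\alpha}\lesssim\la^{1/6+\e}\beta^{5/6-\alpha}.
\]
Summing over $\beta$ and using duality proves \eqref{eq:explicit}.

For $\alpha\le1/2$, the saving $(1-2\alpha)/12$ is Proposition \ref{prop:crit}(1). It remains to find $\delta_0$. Propositions \ref{prop:crit}(2) and \ref{prop:critical} give
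\begin{equation}\label{eq:half}
\|\psi\|_{L^2(\mu)}\lesssim\la^{1/4-\eta/4+\e}\qquad\text{for }\alpha\ge1/2.
\end{equation}
Now let $\alpha=1/2-\tau$ with $\tau>0$. Convolve $\nu$ with the uniform probability measure on $[0,\la^{-2}]$. The result has dimension $1/2$, with constant $O(\la^{2\tau})$. Because of the standard bound $\|\nabla\psi\|_\infty\lesssim\la^{3/2}$, this changes $\|\psi\|_{L^2(\mu)}$ by $O(1)$. So \eqref{eq:half} gives $\|\psi\|_{L^2(\mu)}\lesssim\la^{1/4+\tau-\eta/4+\e}$. As $\gamma(\alpha)=1/4+\tau/2$, the saving is at least $\max\{\tau/6,\eta/4-\tau/2\}\ge\eta/16$. We may take $\delta_0=\eta/16$. \qed

\section{Proof of Theorem~\ref{thm:general}}\label{sec:general}

The bound \eqref{eq:small} is Proposition \ref{prop:crit}(1). From now on $1/2<\alpha\le1$, and we fix $\alpha'\in(1/2,\alpha)$.

We pass to the Klein model, in which $\BH$ is the unit disc and geodesics are chords. On compact sets the hyperbolic and Euclidean distances are comparable. Formula \eqref{eq:poisson} becomes an average over $\zeta\in S^1$, with
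\[
\sP(x,\zeta)=\frac{\sqrt{1-|x|^2}}{1-x\cdot\zeta}.
\]
An \emph{$r$-tube} is the $r$-neighborhood of a line. We use the following theorem of Ren, in the case $d=2$ and $k=\e=1$ of his notation.

\begin{theorem}[{\cite[Theorem 1.13]{Ren23}}]\label{thm:ren}
There are $N_0$ and $K_0$, depending on $\alpha$ and $\alpha'$, with the following property. Let $r_0\le1$ and $K\ge K_0$. Let $\mu,\nu$ be measures of dimension $\alpha$ and mass at most $1$, supported on subsets $E_1,E_2$ of the unit disc at distance $\sim1$. Let $\cA\subset E_1\times E_2$ be the set of pairs which lie in a common $r_0$-tube $\tau$ with $(\mu+\nu)(\tau)\ge1/K$. Then there is a set $\cB\subset E_1\times E_2$ with $(\mu\times\nu)(\cB)\lesssim1/K$ such that, for every $x\in E_1$ and every $r$-tube $\tau$ through $x$,
\[
\nu\{y\in\tau:(x,y)\notin\cA\cup\cB\}\lesssim(K/r_0)^{N_0}r^{\alpha'}.
\]
The implied constants depend on $C_\mu$, $C_\nu$, $\alpha$ and $\alpha'$.
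\end{theorem}

Given $\mu$ on $Y$, parameters $K$ and $r_0$, and $g\in\Omega$, let $\cA_g$ be the set of pairs of points which lie in a common $r_0$-tube $\tau$ with $(\mu+g_*\mu)(\tau)\ge1/K$.

\begin{lemma}\label{lem:tubes}
There is $c_1=c_1(\alpha)>0$ with the following property. Let $r_0=\la^{-c_1}$ and $K=\la^\kappa$, where $\kappa\in(0,c_1]$ is fixed. Let $\mu$ be $\alpha$-Frostman on $Y$. Suppose that there is a curve $\cC$ such that $(\mu\times g_*\mu)(\cA_g)\lesssim1/K$ for all $g\in\Omega\setminus\cC_{1/K}$. Then
\[
\|\psi\|_{L^2(\mu)}^2\lesssim\la^{1/2}K^{-1/30}.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:stop} with $s=1/2$ and $r_1\sim\la^{-1/(4C_1)}$, and group the sets $E_Q$ by their side $r_Q$. This writes $\mu$ as a sum of $O(\log\la)$ measures, one of which is the uncovered part. By Proposition \ref{prop:crit}(2), it suffices to verify \eqref{eq:J} for each of them with $L=K^{1/13}$. On $D_1\times D_2$ we have
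\begin{equation}\label{eq:trivial}
\varphi_t(x,gy)\lesssim\la^{-1/2}L^{1/2}.
\end{equation}
For the uncovered part this gives $J\lesssim\la^{-1/2}L^{1/2}r_1$, which is acceptable if $c_1$ is small.

Now consider the sets with $r_Q=r$, where $\la^{-1/4}\lesssim r\le r_1$. Fix $g,t,D_1,D_2$ as in \eqref{eq:J}, and let $f_1,f_2$ vanish outside $D_1,D_2$. Let $\mu_i$ be the restrictions of $\mu$ to the sets which meet $D_1$. Let $\nu_j$ be the images under $g$ of the restrictions to the sets which meet $D_2$. Denote their masses by $m_i$ and $n_j$, and choose points $x_i$ and $y_j$ in their supports. Put
\[
v_i(\zeta)=\int \sP(x,\zeta)^{\frac12+it}f_1(x)\,d\mu_i(x),\qquad w_j(\zeta)=\int \sP(y,\zeta)^{\frac12-it}f_2(g^{-1}y)\,d\nu_j(y).
\]
Then $J=\sum_{i,j}J_{ij}$, where $J_{ij}=\int_{S^1}v_iw_j\,d\zeta$. Lemma \ref{lem:stop} gives $\int|\varphi_t(x,y)|\,d\mu_i(y)\lesssim m_i(\la r)^{-1/2}\log\la$, and similarly for $\nu_j$. By Schur's test,
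\begin{equation}\label{eq:schur}
\sum_i\frac{\|v_i\|_2^2}{m_i}+\sum_j\frac{\|w_j\|_2^2}{n_j}\lesssim(\la r)^{-1/2}\log\la.
\end{equation}

Along $S^1$, the function $\log \sP(x,\zeta)-\log \sP(y,\zeta)$ has derivative
\[
\pm\frac{\det(x-\zeta,y-\zeta)}{(1-x\cdot\zeta)(1-y\cdot\zeta)}.
\]
Let $\Sigma_{ij}=\{\zeta:|\det(x_i-\zeta,y_j-\zeta)|\le2Cr\}$ with $C$ large. Split $J_{ij}$ with the cutoff $\chi(\det(x_i-\zeta,y_j-\zeta)/Cr)$, where $\chi$ is as in Section \ref{sec:main}. Where the cutoff is not $1$, the derivative above has size $\gtrsim r$ for $x,y$ in the supports of $\mu_i,\nu_j$. Each integration by parts then gains a factor $\la r^2\gtrsim\la^{1/2}$. Hence
\begin{equation}\label{eq:arc}
|J_{ij}|\lesssim\int_{\Sigma_{ij}}\Big(\frac{n_j}{m_i}|v_i|^2+\frac{m_i}{n_j}|w_j|^2\Big)d\zeta+\la^{-10}.
\end{equation}

The distance between the supports of $\mu'=\sum\mu_i$ and $\nu'=\sum\nu_j$ is $\gtrsim1/L$, and it is comparable to the diameter of their union. So Theorem \ref{thm:ren} applies after a translation and a dilation by a factor between $1$ and $O(L)$. The dilation does not increase the constants in \eqref{eq:dim}, and the resulting set $\cA$ corresponds to a subset of $\cA_g$. Applying the theorem in both orders, we obtain a set $\cB'$ with $(\mu'\times\nu')(\cB')\lesssim1/K$ such that
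\begin{equation}\label{eq:thin}
\nu'\{y\in\tau:(x,y)\notin\cB'\}\lesssim\Theta:=(K/r_0)^{N_0}Lr^{\alpha'}
\end{equation}
for every $O(r)$-tube $\tau$ and every $x\in\tau\cap\operatorname{supp}\mu'$. The same holds with the two measures exchanged.

Call $(i,j)$ \emph{bad} if $(\mu_i\times\nu_j)(\cB')>m_in_j/2$, and \emph{good} otherwise. The sum of $m_in_j$ over the bad pairs is $O(1/K)$. By \eqref{eq:trivial} and the Cauchy--Schwarz inequality, the bad pairs contribute $O(\la^{-1/2}L^{1/2}K^{-1/2})=O(\la^{-1/2}L^{-6})$ to $J$.

Fix $i$ and $\zeta$. The support of $\mu_i$, and the support of every $\nu_j$ with $\zeta\in\Sigma_{ij}$, lie in one $O(r)$-tube around the line through $x_i$ and $\zeta$. Integrating \eqref{eq:thin} against $\mu_i$, we see that the sum of $n_j$ over those $j$ for which $(i,j)$ is good and $\zeta\in\Sigma_{ij}$ is $O(\Theta)$. The same holds with $i$ and $j$ exchanged. By \eqref{eq:arc} and \eqref{eq:schur}, the good pairs contribute
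\[
\lesssim\Theta(\la r)^{-1/2}\log\la\le\la^{-1/2}\la^{(2N_0+1)c_1}r_1^{\alpha'-1/2}\log\la.
\]
Since $\alpha'>1/2$, this is $O(\la^{-1/2}L^{-6})$ when $c_1$ is small.
\end{proof}

We now prove \eqref{eq:large}, with $r_0=\la^{-c_1}$ throughout. Suppose first that $\mu$ is carried by an $r_0$-tube $\tau_0$ around a line $\ell$. We apply Lemma \ref{lem:tubes} with $K=r_0^{-1/10}$ and $\cC=\cC(\ell)$. If $g\in\Omega\setminus\cC_{1/K}$, then $\ell$ and $g\ell$ are at distance $\gtrsim1/K$ in the space of lines. The points of $\tau_0\cap Y$ within $K^{-4}$ of $g\ell$ thus form a set of diameter $O(K^{-3})$, whose $\mu$-measure is $O(1/K)$. In the same way, the points within $K^{-4}$ of $\ell$ have $g_*\mu$-measure $O(1/K)$.

Let $x\in Y$ and $y\in gY$ lie outside these two sets, and let $\tau$ be an $r_0$-tube containing both. Since $y$ is at distance at least $K^{-4}$ from $\ell$, the set $\tau\cap\tau_0\cap Y$ has diameter $O(r_0K^4)=O(K^{-6})$. Hence $\mu(\tau)\lesssim K^{-3}$, and likewise $g_*\mu(\tau)\lesssim K^{-3}$. So $(x,y)\notin\cA_g$, and Lemma \ref{lem:tubes} gives
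\begin{equation}\label{eq:onetube}
\|\psi\|_{L^2(\mu)}^2\lesssim\la^{1/2}r_0^{1/300}.
\end{equation}

For a general $\mu$, take $K=r_0^{-1/600}$. Fix $C\ge1$ such that $Y\cap g^{-1}\tau$ lies in a $Cr_0$-tube for every $r_0$-tube $\tau$ and every $g\in\Omega$. As long as some $Cr_0$-tube has remaining mass at least $1/(2K)$, remove it. This stops after at most $2K$ steps. Each removed tube is covered by $O(1)$ $r_0$-tubes, to which \eqref{eq:onetube} applies. For the measure which remains, every set $\cA_g$ is empty, so Lemma \ref{lem:tubes} applies with any curve. Altogether
\[
\|\psi\|_{L^2(\mu)}^2\lesssim\la^{1/2}\big(Kr_0^{1/300}+K^{-1/30}\big)\lesssim\la^{1/2}K^{-1/30}.
\]
This is \eqref{eq:large} with $\delta_1(\alpha)=c_1(\alpha)/36000$. \qed

\end{document}
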